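\documentclass[12pt,a4paper]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\qed}{\hfill $\square$}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}

\begin{center}
{\Large \bf Diffraction of square-triangle random tilings:}

\bigskip
{\Large \bf absence of Bragg peaks}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{8mm}
\begin{abstract}
The square-triangle random tiling, the standard model of an entropically
stabilized twelvefold quasicrystal, is studied in the thermodynamic limit of its
transfer matrix ensembles. We prove that, for almost every tiling with squares in
all three orientations, the vertex set has no Bragg peak except at the origin.
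The remaining tilings carry no entropy. We also show that the phason fluctuations
over a distance $X$ are at least of order $\sqrt{\log X}$. Both results follow
from a Mermin-Wagner inequality for discrete translations, which we derive from
the Yang-Baxter equation.
\end{abstract}

\subsection*{Introduction}

A quasicrystal is recognized by a diffraction image with sharp peaks and a
symmetry that no lattice can have. For cut and project sets, the origin of such
peaks is rigorously known \cite{Hof}. The random tiling picture \cite{Henley}
explains the symmetry differently: all tilings by a given set of tiles are
admitted, and the symmetric phase is selected by its entropy. Whether sharp peaks
survive this disorder depends on the fluctuations of the phason coordinate. In
the plane, an elastic approximation predicts a logarithmically growing variance.
Every Bragg peak but the central one should then give way to a power law
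singularity.

Baake and H\"offe \cite{BH} determined the spectral type of the domino and
lozenge random tilings. There, the scatterers stay on a periodic set, and Bragg
peaks persist. As the next problem, they proposed the planar random tilings with
8-, 10- or 12-fold symmetry, whose spectrum is expected to be continuous away
from the origin. To our knowledge, this has not been proved for any of them.

The usual tools do not apply. The classical theorem against crystalline order in
two dimensions \cite{Mermin,FP} needs a continuous symmetry, and a tiling by
rigid tiles has none that acts on the phason coordinate. The known proofs of
roughness for discrete surfaces use determinants \cite{KOS}, or monotonicity
properties of a scalar height function \cite{Sheffield,DKMO}. Non-crystallographic
symmetry, however, requires a phason coordinate with at least two components.
For the twelvefold square-triangle model, there are detailed simulations
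\cite{OH} and a Bethe ansatz solution \cite{Widom,Kalugin}. They support the
elastic picture through the entropy and the elastic constants, but give no
rigorous information on correlations.

In this article, we prove the absence of Bragg peaks for the square-triangle
model (Theorem~\ref{thm1}), along with a phason roughness of at least the
predicted order (Theorem~\ref{thm2}). The ensembles are the infinite volume
limits of the cylinder ensembles of \cite{Widom,Kalugin}, the twelvefold sector
included. One limitation should be stated at once. We do not prove that these
limits are ergodic. The theorems hold for almost every ergodic component in which
squares occur in all three orientations. Such components are shown to be present
and to carry all the entropy, but we do not exclude that degenerate components
have positive weight.

The idea is to replace the missing symmetry by a spectral parameter. The transfer
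matrix belongs to a commutative algebra which contains one-parameter families
that join lattice translations to the identity, and the Yang-Baxter equation
makes such a deformation local. The algebraic input is essentially known. Our
first family is that of \cite{ZJ}, see also \cite{dGN,KT}, and the second one
comes from the nil-Coxeter algebra \cite{FS,Lam}. The first order form of the
Yang-Baxter equation has been used before to construct irreversible dynamics that
preserve Gibbs measures \cite{BB,NP}, compare also \cite{Toninelli}. These
dynamics suggested the present argument, and the logarithmic cutoff is the usual
one from proofs of the Mermin-Wagner theorem. What is new is the use of these
ingredients to destroy long-range order, and an exact variance identity that
makes a priori estimates on the ensemble unnecessary.

The article is organized as follows. We first recall how Bragg intensities are
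computed for a stationary random point set. We then describe the model, its
commuting transfer matrices and its ensembles. An intermediate section contains
the basic inequality, and the section after it the two theorems. An addendum
deals with the degenerate tilings, and we close with some open questions.

\subsection*{Some facts on Bragg peaks}

Let $\Lambda\subset\RR^2$ be uniformly discrete and $Q_r=[-r,r]^2$. The
{\em autocorrelation} of $\Lambda$ is the vague limit $\gamma$ of
$(2r)^{-2}\sum_{x,y\in\Lambda\cap Q_r}\delta_{x-y}$, if it exists. Its Fourier
transform $\hat{\gamma}$ is a positive measure, the {\em diffraction measure},
whose atoms are the {\em Bragg peaks}. By \cite[Thm.\ 3.2]{Hof},
\begin{equation}\label{hof}
  \hat{\gamma}(\{k\}) \; = \; \lim_{r\to\infty}\frac{1}{(2r)^2}
  \int_{Q_r} e^{-2\pi i k\cdot y}\,\gamma(dy) \, .
\end{equation}

Our point sets arise in the following way. The group $\ZZ^2$ acts by shifts
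$\tau_z$ on a space $\Omega$ with an invariant probability measure $m$. To each
$\omega\in\Omega$ belongs a map $h=h_\omega:\ZZ^2\to\RR^2$, bi-Lipschitz with
constants independent of $\omega$, such that each $h(z)$ takes finitely many
values and $h_\omega(z+z')=h_\omega(z)+h_{\tau_z\omega}(z')$. We put
$\Lambda=h(\ZZ^2)$. For $k\in\RR^2$, let $\theta(y)=e^{-2\pi ik\cdot y}$. Then
\begin{equation}\label{koop}
  (U_z g)(\omega) \; = \; \theta\bigl(h_\omega(z)\bigr)\, g(\tau_z\omega)
\end{equation}
defines a unitary representation of $\ZZ^2$ on $L^2(m)$. Denote by $\Xi$ the
projection of the constant function $1$ onto the vectors fixed by all $U_z$, and
by $\Phi$ its projection onto the vectors fixed by $U_{(1,0)}$. The mean ergodic
theorem gives
\begin{equation}\label{phi}
  \Phi \; = \; \lim_{N\to\infty}\frac{1}{N}\sum_{X=1}^{N}\theta\bigl(h(X,0)\bigr)
  \, , \qquad \|\Xi\|^2 \;\leq\; \|\Phi\|^2 \; = \; \EE\,\Phi \, .
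\end{equation}

If $m$ is ergodic, one almost surely has $h(z)=Az+o(|z|)$ with an invertible
matrix $A$, so $\Lambda$ has density $d=|\det A|^{-1}$. By the pointwise ergodic
theorem, $\gamma$ exists almost surely and equals $d\sum_z m(h(z)\in\cdot\,)$.
The limit in (\ref{hof}) is thus $d^2$ times the mean of
$\EE\,\theta(h(z))=\langle U_z1,1\rangle$ over growing parallelograms. Hence,
\begin{equation}\label{bragg}
  \hat{\gamma}(\{k\}) \; = \; d^2\,\|\Xi\|^2 \qquad\text{for all } k\in\RR^2 .
\end{equation}
The same $\gamma$ is obtained with balls in place of squares.

Throughout, $[P]$ is $1$ if the statement $P$ is true and $0$ otherwise, and $C$
denotes absolute constants that may change from line to line.

\subsection*{Square-triangle tilings and their transfer matrices}

\subsubsection*{Preliminaries}

We identify $\RR^2$ with $\CC$ and put
\begin{equation}
  \xi=e^{2\pi i/3}, \qquad v_0=e^{-i\pi/12}, \qquad v_1=\sqrt{2}, \qquad
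  v_2=e^{i\pi/12},
\end{equation}
so that $v_0+\xi v_1+\xi^2v_2=0$. The point $x+j\xi$ of the triangular lattice
$\Gamma=\ZZ+\ZZ\xi$ is written as $(x,j)$. Let $\Omega$ be the set of labellings
of the edges of $\Gamma$ by {\em letters} $0,1,2$ such that each elementary
triangle, read counterclockwise, shows $000$, $222$ or a cyclic permutation of
$012$.

For $\omega\in\Omega$, define $h$ by $h(0)=0$ and $h(z+u)-h(z)=uv_s$ whenever the
edge from $z$ to $z+u$ has label $s$. Triangles of the first two kinds become
equilateral unit triangles. The others become halves of unit squares, with the
label $1$ on the diagonal. Orientations are preserved and no edge is turned by
more than $\pi/12$, so the piecewise affine extension of $h$ is a bi-Lipschitz
homeomorphism of the plane. We obtain a tiling by squares and triangles with
vertex set $\Lambda=h(\Gamma)$. Up to a rotation, every edge-to-edge tiling by
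these tiles with a distinguished vertex arises in this way. This is the usual
lattice form of the model \cite{Widom,dGN,Purbhoo}.

The vertices lie in the module $M=\ZZ[\xi]v_0+\ZZ[\xi]v_2$, which is dense in
$\CC$ and free of rank $4$. Seen as a subset of $M\simeq\ZZ^4$, the set $\Lambda$
is the {\em lift} of the tiling. Because of
\begin{equation}\label{basis}
  \xi v_0=\xi v_2+v_1-v_0 \, , \qquad \xi v_1=\xi v_2+v_2-v_0 \, ,
\end{equation}
the vectors $v_0,v_1,v_2,\xi v_2$ form a basis of $M$. We write $q_s(y)$ for the
coefficient of $v_s$ in $y\in M$.

Squares come in three orientations, one for each direction of an edge with label
$1$. Let $\Omega_+\subset\Omega$ be the set of tilings in which all three occur.

The {\em line} $j$ carries the word $w^j$, where $w^j_x$ is the label of the edge
from $(x-1,j)$ to $(x,j)$. The {\em row} $j$ is the strip between the lines $j-1$
and $j$. It is cut into {\em cells} by the {\em slanted} edges, those of
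direction $\xi$, and the cell in column $x$ has the bottom label $w^{j-1}_x$. We
record a cell as $(l,s,s',r)$, with its left, bottom, top and right label. The
rule for triangles admits precisely the nine cells
\begin{equation}\label{cells}
\begin{array}{lllll}
 (0,0,0,0), & (0,1,0,2), & (2,0,1,0), & (2,1,1,2), & (0,2,2,0), \\
 (2,2,2,2), & (1,2,0,2), & (2,0,2,1), & (1,0,0,1), &
\end{array}
\end{equation}
and each of them determines the label of its short diagonal.

\subsubsection*{Two commuting families}

We need two vertex models with a parameter $t\geq0$. In both, a {\em marked} cell
has weight $t$, and the other admitted cells have weight $1$.

{\em Family $E$} consists of the cells (\ref{cells}) and the marked cell
$(2,0,0,2)$. As before, going up a slanted edge with label $c$ changes $h$ by
$\xi v_c$. The marked cell is then a thin rhombus.

{\em Family $F$} consists of the cells $(l,s,l,s)$ for all $l,s$, and the marked
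cells $(l,s,s,l)$ for $l>s$. Here, going up a slanted edge with label $c$ changes
$h$ by $-v_c$. This is consistent because $v_l+v_s=v_{s'}+v_r$ for each cell.

For either family, let $L_{lr}(t)$ be the $3\times3$ matrix whose $(s,s')$ entry
is the weight of $(l,s,s',r)$. Two cells on top of each other, with parameter $t$
below and $t'$ above, are described by
$V(t,t')_{(a,b),(c,d)}=L_{bd}(t)L_{ac}(t')$. Here, $(a,b)$ are the upper and
lower label on the left, and $(c,d)$ those on the right. Let $\partial$ be the
matrix on pairs of letters with $\partial_{(a,b),(b,a)}=1$ for $a>b$, and zero
entries otherwise. The following Yang-Baxter equations are known \cite{ZJ,FS}. We
include the verification, since the conventions matter later.

\begin{lemma}\label{ybe}
For both families,
\begin{equation}\label{rll}
  \bigl(1+(t-t')\partial\bigr)\,V(t,t') \; = \;
  V(t',t)\,\bigl(1+(t-t')\partial\bigr)\, .
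\end{equation}
\end{lemma}
{\sc Proof}: In family $F$, a cell takes $(l,s)$ to $(s',r)$ by the matrix
$1+t\partial$. Let $\partial_1$ and $\partial_2$ act on the first and the last
two letters of a word of length three, and put $g_i(t)=1+t\partial_i$. Then
(\ref{rll}) reads $g_1(t-t')g_2(t)g_1(t')=g_2(t')g_1(t)g_2(t-t')$. This follows
from $\partial_i^2=0$ and
$\partial_1\partial_2\partial_1=\partial_2\partial_1\partial_2$.

For family $E$, with matrix units $e_{ss'}$ and $p\in\{0,1\}$, we have
\[
\begin{array}{c}
  L_{00}=e_{00}+e_{22}, \qquad L_{11}=e_{00}, \qquad
  L_{22}=te_{00}+e_{11}+e_{22}, \\[1mm]
  L_{p2}=e_{p+1,0}, \qquad L_{2p}=e_{0,p+1}, \qquad L_{01}=L_{10}=0 .
\end{array}
\]
After division by $t-t'$, the entries of (\ref{rll}) are
\begin{multline*}
  [b=d=2]\,e_{00}L_{ac}(0)-[a=c=2]\,L_{bd}(0)\,e_{00} \\
  = \; [c<d]\,L_{bc}(t')L_{ad}(t)-[a>b]\,L_{ad}(t)L_{bc}(t') \, .
\end{multline*}
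If $b=c=2$, all four terms vanish. If $b=2>c$, the claim is
$[d=2]\,e_{00}L_{ac}=[c<d]\,e_{0,c+1}L_{ad}(t)$. For $d<2$, both sides are zero.
For $d=2$, both are $[a=c]\,e_{00}$ if $a<2$, and $e_{0,c+1}$ if $a=2$. The case
$c=2>b$ follows by transposition, as $L_{lr}^{T}=L_{rl}$. If $b,c<2$, the left
side vanishes, and so does the right side unless $b=c$. In that last case,
$L_{bb}$ commutes with $L_{ad}$ for $a,d>b$, while $L_{bb}L_{ad}=0$ for
$a\leq b<d$ and $L_{ad}L_{bb}=0$ for $d\leq b<a$. \qed \smallskip

Fix positive integers $\bs{n}=(n_0,n_1,n_2)$ with sum $L$, and consider periodic
words of length $L$ in which the letter $s$ occurs $n_s$ times. Rows of either
family preserve these numbers. The transfer matrices $E(t)$ and $F(t)$ have as
$(w,w')$ entry the total weight of the periodic rows with bottom $w$ and top
$w'$. So $E(0)$ is the transfer matrix of the tilings, and $F(0)$ shifts a word
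one step to the right. Finally, let $H=\sum_{x=1}^L\partial_x$, where
$\partial_x$ acts on the letters at $x$ and $x+1$. This matrix is irreducible,
since it has the graph of the multi-type totally asymmetric exclusion process on
a ring. Let $\psi$ and $\psi^*$ be its positive right and left eigenvectors, with
$\sum_w\psi^*(w)\psi(w)=1$.

\begin{lemma}\label{pf}
The vectors $\psi$ and $\psi^*$ are shift invariant, and they are right and left
eigenvectors of all $E(t)$ and $F(t)$. For either family, the eigenvalue
$\lambda(t)$ satisfies
\begin{equation}\label{bounds}
  0<\lambda(0)\leq\lambda(t)\leq(1+t)^L\lambda(0)\, , \qquad
  1\leq t^{-N_*}\lambda(t)\leq(1+2/t)^L
\end{equation}
for $t>0$, where $N_*=n_0$ for $E$ and $N_*=n_0+n_1$ for $F$. This is the largest
possible number of marks in a row. It is attained only by the rows with all
slanted labels equal to $2$, in which top and bottom word agree.
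\end{lemma}
{\sc Proof}: The diagonal reflection
$(l,s,s',r)\mapsto(2-s,2-l,2-r,2-s')$ preserves the weights of both families.
Therefore, (\ref{rll}) also holds for the matrix $W(t,t')$ of two neighbouring
cells in a row, with parameter $t$ on the left and $t'$ on the right, and with
$\partial$ acting on the horizontal letters. Differentiating in $t$ at $t=t'$
gives $\partial W-W\partial=W_2-W_1$, where $W_1$ and $W_2$ are the two partial
derivatives. Summed around the ring, the right side telescopes. So $H$ commutes
with $E(t)$ and $F(t)$, and in particular with the shift. The first claims follow
because the Perron-Frobenius eigenvalue of $H$ is simple.

Now, $\lambda(t)$ is increasing and bounded by the largest row sum of the matrix.
An $F$-row is determined by its bottom word and its set of marked columns, and
columns with bottom letter $2$ are never marked. This gives all claims for $F$,
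with $\lambda_F(0)=1$. In an $E$-row, a bottom letter $1$ forces the right label
$2$, and a cell with $s\neq0$ is determined by $(l,s)$. A cell with $s=0$ is
determined by $(l,r)$, and it is marked precisely when $r=2$. So the row is
determined by the bottom word and the right labels at its zeros, and the row sums
are at most $(t+2)^{n_0}$. This proves the second bound in (\ref{bounds}) and the
statement on $N_*$.

It remains to show $\lambda_E(t)\leq\lambda_E(0)\lambda_F(t)$. Take an $E$-row
from $w$ to $w'$, with set $S$ of marked columns. A maximal run of $i$ marked
cells is followed by a cell $(2,s,s',r)$ with $s'\in\{1,2\}$. Replace these $i+1$
cells by
\[
  (2,0,s',s'-1), \quad i-1 \text{ copies of } (s'-1,0,0,s'-1), \quad
  (s'-1,s,0,r),
\]
all of which appear in (\ref{cells}). Doing so for every run, we get an unmarked
row from $w$ to a word $w''$, in which the corresponding pieces $0\cdots0s'$ of
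$w'$ have become $s'0\cdots0$. The $F$-row with bottom $w''$ and marked columns
$S+1$ has the shift of $w'$ as its top. The original row can be recovered from
the two new ones. Hence $E(t)\psi\leq E(0)F(t)\psi$ entrywise. \qed

\subsubsection*{The ensembles}

For either family and $t\geq0$, let $\PP_t$ be the stationary Markov measure on
the infinite cylinder under which $i$ prescribed consecutive rows, leading from
$w$ to $w'$ with $N$ marks in total, have probability
\begin{equation}\label{markov}
  \psi^*(w)\,t^N\,\psi(w')\,/\,\lambda(t)^i \, .
\end{equation}
The law of a single line is $\psi^*\psi$, for both families and all $t$. As
$t\to\infty$, the rows concentrate on those with $N_*$ marks, and we call the
limit $\PP_\infty$.

Write $\mu_{\bs{n}}$ for the measure $\PP_0$ of family $E$, seen as a
$\Gamma$-invariant measure on the periodic elements of $\Omega$. It has maximal
entropy, $\log\lambda_E(0)$ per row, among the measures on tilings of the
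cylinder with the given $\bs{n}$. It is the only such stationary measure when
$E(0)$ is irreducible. In general, it is the one obtained by letting the fugacity
of thin rhombi tend to zero.

A {\em limit state} is a weak limit $\mu$ of measures $\mu_{\bs{n}}$ along a
sequence with $n_0,n_1,n_2\to\infty$. Limit states exist by compactness. They are
translation invariant, and they are Gibbs measures: given the tiling outside a
bounded region, all completions are equally likely. The twelvefold sector of
\cite{Widom,Kalugin} is
\begin{equation}\label{twelve}
  n_0=n_2 \, , \qquad n_1/L\;\longrightarrow\; 2/\sqrt{3}-1 \, .
\end{equation}

The reflection $y\mapsto-\bar{y}$ of the plane reverses the words and exchanges
the labels $0$ and $2$. It preserves the rule for triangles, the matrix $H$ and
the set $\Omega_+$. So it maps $\mu_{(n_0,n_1,n_2)}$ to $\mu_{(n_2,n_1,n_0)}$,
and limit states to limit states.

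\subsection*{Intermezzo: A Mermin-Wagner inequality}

In this section, we work on a fixed cylinder and treat both families at once. Put
$\sigma=1$ for family $E$ and $\sigma=2$ for family $F$, and let $n=n_\sigma\geq
5$. The letters $\sigma$ will serve as a coordinate system.

\begin{lemma}\label{interlace}
A cell with bottom letter $\sigma$ has right label $2$. If $x<x'$ are consecutive
positions of $\sigma$ in the bottom word of a row, the top word has exactly one
$\sigma$ in $(x,x']$.
\end{lemma}
{\sc Proof}: The first claim is read off from the cells. In family $F$, the label
$2$ that leaves column $x$ travels through marked cells to the first unmarked
one, at the latest in column $x'$, and becomes its top letter. After that, no $2$
is picked up before column $x'$. In family $E$, a top letter $1$ occurs only in
$(2,1,1,2)$ and $(2,0,1,0)$. The latter cell is the only one that starts a
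stretch of slanted labels $0$, and only $(0,1,0,2)$ ends such a stretch. The cell
in column $x'$ is $(2,1,1,2)$ or $(0,1,0,2)$, and either case gives exactly one
top letter $1$. \qed \smallskip

We can thus number the positions $x^j_k$ of $\sigma$ on line $j$ so that
\begin{equation}\label{strands}
  x^j_k \; < \; x^{j+1}_k \;\leq\; x^j_{k+1} \, , \qquad x^j_{k+n}=x^j_k+L \, .
\end{equation}
On the cylinder, $k$ runs through $\ZZ/n\ZZ$, and we choose one of the $n$
possible numberings uniformly at random. The resulting law, still called $\PP_t$,
is invariant under translations of $(k,j)$.

The {\em block} $\alpha=(k,j)$ consists of the cells of the rows $j$ and $j+1$ in
the columns $(x^{j-1}_k,x^{j-1}_{k+1}]$. Let ${\cal F}_\alpha$ be the
$\sigma$-field generated by the numbering on line $j-1$ and the labels of all
edges that are not interior to this block. Refilling the block can move $x^j_k$,
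but no other $x^{j'}_{k'}$. Define $D_\alpha$ as the number of marks in the lower
half of the block minus the number of marks in its upper half. With $N_j$ the
number of marks in row $j$, we have
\begin{equation}\label{rowsum}
  \sum_{k\in\ZZ/n\ZZ}D_{(k,j)} \; = \; N_j-N_{j+1} \, .
\end{equation}

Let $0<t<\infty$. Since $\psi$ does not depend on $t$, the conditional generating
function of $N_j$, given everything up to line $j-1$, is
$\lambda(tz)/\lambda(t)$. So {\em $N_j$ is independent of everything up to line
$j-1$}. In particular, the $N_j$ are i.i.d., and we denote their variance by
$\kappa(t)$.

\begin{lemma}\label{ward}
One has $\EE_t(D_\alpha\mid{\cal F}_\alpha)=0$. Moreover, for every real function
$\chi$ of finite support on $\ZZ/n\ZZ\times\ZZ$,
\begin{equation}\label{energy}
  \EE_t\Bigl(\sum_\alpha\chi_\alpha D_\alpha\Bigr)^2 \;\leq\;
  \frac{\kappa(t)}{n}\sum_{\alpha\sim\beta}(\chi_\alpha-\chi_\beta)^2 ,
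\end{equation}
where the sum is over ordered pairs that differ by at most $1$ in each
coordinate.
\end{lemma}
{\sc Proof}: By Lemma~\ref{interlace}, both slanted boundary edges of the lower
half of a block have label $2$. Let $a$ and $c$ be the labels of the upper left
and upper right slanted edge. Let ${\cal V}(t,t')$ be the product of the matrices
$V(t,t')$ along the block, evaluated at its bottom and top word. The partition
function of the block is $Z(t,t')={\cal V}(t,t')_{(a,2),(c,2)}$, and ${\cal V}$
satisfies (\ref{rll}).

Take the entry $(a,2),(c,2)$ of that equation. On the left side, $\partial$ does
not contribute, because $a>2$ is impossible. On the right side, it contributes a
multiple of $[c<2]\,{\cal V}(t',t)_{(a,2),(2,c)}$. This vanishes, because the
last bottom letter is $\sigma$ and forces the lower right label to be $2$. Hence
$Z(t,t')=Z(t',t)$. Given ${\cal F}_\alpha$, the fillings of the block are
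distributed in proportion to their weights. So the conditional mean of $D_\alpha$
is $t$ times the difference of the two partial derivatives of $\log Z$ at
$(t,t)$, which is zero.

Put $J_{\alpha\beta}=\EE_t(D_\alpha D_\beta)$. It vanishes whenever $D_\beta$ is
${\cal F}_\alpha$-measurable. Let $\alpha=(k,j)$ and $\beta=(k',j')$. Such
measurability is clear for $|j-j'|\geq2$, and for $j'=j$ with $k'\neq k$. By
(\ref{strands}), the columns of $\beta$ lie within those of the blocks $(k',j)$
and $(k'+1,j)$ if $j'=j+1$, and within those of $(k'-1,j)$ and $(k',j)$ if
$j'=j-1$. So $J_{\alpha\beta}=0$ unless $\alpha\sim\beta$.

Summing (\ref{rowsum}) over the lines $j-1,j,j+1$ gives $N_{j-1}-N_{j+2}$, which
is ${\cal F}_\alpha$-measurable. Therefore $\sum_\beta J_{\alpha\beta}=0$, and
the left side of (\ref{energy}) equals
$-\frac{1}{2}\sum_{\alpha\sim\beta}J_{\alpha\beta}(\chi_\alpha-\chi_\beta)^2$.
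Finally, the terms in (\ref{rowsum}) are orthogonal and identically distributed.
This gives the exact identity $nJ_{\alpha\alpha}=2\kappa(t)$, whence
$|J_{\alpha\beta}|\leq2\kappa(t)/n$. \qed \smallskip

We need no bound on $\kappa(t)$ for any particular $t$. An integrated one
suffices, and it follows from convexity.

\begin{lemma}\label{integral}
One has $\int_0^\infty\sqrt{\kappa(t)/L}\;\,dt/t\leq C$.
\end{lemma}
{\sc Proof}: The function $e(t)=\EE_t(N_1)/L$ satisfies $te'(t)=\kappa(t)/L$. By
Jensen's inequality and (\ref{bounds}),
\[
  2^{Le(t)}\leq\frac{\lambda(2t)}{\lambda(t)}\leq(1+2t)^L, \qquad
  2^{N_*-Le(t)}\leq\frac{2^{N_*}\lambda(t/2)}{\lambda(t)}\leq(1+4/t)^L .
\]
So $0\leq e(t)\leq3t$ and $0\leq N_*/L-e(t)\leq6/t$. The increment of $e$ on
$[2^i,2^{i+1}]$ is thus at most $6\cdot2^{-|i|}$, for all $i\in\ZZ$. By the
Cauchy-Schwarz inequality, this interval contributes at most $C\,2^{-|i|/2}$ to
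the integral. \qed \smallskip

We can now show that distant observers cannot tell whether a row between them has
the parameter $0$ or $\infty$.

\begin{prop}\label{mw}
Let $K,X,X'\geq1$ and $R\geq8$ be integers with $n\geq X+X'+2R$. Let $G$ be a
function on $M\times\{0,1,2\}^{X'}$ with $|G|\leq1$, such that $G(y,\cdot)=0$
whenever $q_\sigma(y)<R$. Let $f$ be the indicator of the event that $\sigma$
occurs among $w^1_{1-K},\ldots,w^1_0$, and put
\[
  \varphi(t) \; = \; \EE_t\Bigl(f\cdot
  G\bigl(h(X,0)-h(0,1);\,w^0_{X+1},\ldots,w^0_{X+X'}\bigr)\Bigr) .
\]
Then $|\varphi(0)-\varphi(\infty)|\leq CK/\sqrt{\log R}$.
\end{prop}
{\sc Proof}: Let $G_x$ be the factor $G$ above, translated by $x$ columns, and
let $\Psi$ be the sum of the $G_x$ over
$x^1_0\leq x<\min(x^1_1,\,x^1_0+K)$. Then $|\Psi|\leq K$, and translation
invariance gives $\varphi(t)=\frac{n}{L}\,\EE_t\Psi$. The variable $\Psi$ depends
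only on row $1$ and the numbering. By (\ref{markov}), $t\frac{d}{dt}\EE_t\Psi$ is
therefore the covariance of $\Psi$ and $N_1$. Since $N_2$ has the law of $N_1$
and is independent of $\Psi$, we obtain from (\ref{rowsum})
\begin{equation}\label{deriv}
  t\varphi'(t) \; = \; \frac{n}{L}\,\EE_t\bigl(\Psi\,(N_1-N_2)\bigr)
  \; = \; \frac{n}{L}\sum_{k\in\ZZ/n\ZZ}\EE_t\bigl(\Psi\,D_{(k,1)}\bigr) .
\end{equation}

We claim that $\Psi$ is ${\cal F}_{(k,j)}$-measurable in the following three
cases: if $j\notin\{0,1\}$, if $j=1$ and $k\notin\{0,1\}$, and if $j=0$ and
$|k|\leq R/2$. The first case is clear. In the second, $\Psi$ depends on line $0$
and on the part of row $1$ in the columns $(x^0_0,x^0_2]$ only.

In the third case, refilling the block leaves line $1$ unchanged, and with it the
range of $x$. It alters differences of $h$ only at the interior vertices of the
block and of its periodic copies. The next copy to the right begins at
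$x^{-1}_{k+n}\geq x^0_2+k+n-3\geq x+X+X'$. So $G_x$ is unchanged if
$x+X\geq x^{-1}_{k+1}$. Otherwise, whatever the filling, we have
$x^0_0<x<x+X<x^0_{k+1}$, and line $0$ has at most $R/2$ letters $\sigma$ in
$(x,x+X]$. A slanted edge changes $q_\sigma$ by at most $1$, see (\ref{basis}).
Hence $q_\sigma(h(x+X,0)-h(x,1))\leq R/2+1<R$, and $G_x=0$ for every filling.
This proves the claim.

Now take
\[
  \chi_{(k,j)} \; = \; \max\Bigl(0,\;1-\frac{\log\max(1,|k|,|j|)}{\log(R/2)}\Bigr) ,
\]
where $|k|$ is the distance from $0$ in $\ZZ/n\ZZ$. This function equals $1$ at
$(0,1)$ and $(1,1)$, and it satisfies
$\sum_{\alpha\sim\beta}(\chi_\alpha-\chi_\beta)^2\leq C/\log R$. By the claim and
Lemma~\ref{ward}, only $k=0$ and $k=1$ contribute to (\ref{deriv}), and
$\EE_t(\Psi D_\alpha)=0$ for all other $\alpha$ in the support of $\chi$. Thus
\[
  |t\varphi'(t)| \; = \; \frac{n}{L}\,
  \Bigl|\EE_t\Bigl(\Psi\sum_\alpha\chi_\alpha D_\alpha\Bigr)\Bigr|
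  \;\leq\; CK\sqrt{\frac{\kappa(t)}{L\log R}} \, ,
\]
by (\ref{energy}) and $n\leq L$. Since $\varphi$ is continuous on $[0,\infty]$,
Lemma~\ref{integral} finishes the proof. \qed

\subsection*{Diffraction and phason fluctuations}

Let $\mu$ be a limit state, with expectation $\EE$. Almost surely, the letter $s$
has a density $\rho_s$ on each line, and by stationarity it does not occur on a
line where $\rho_s=0$. The density is the same on all lines, because the
increments of $h$ along two neighbouring lines differ by elements of a finite
subset of $M$. The three orientations of a square produce the three letters on
horizontal edges. So $\rho_0,\rho_1,\rho_2>0$ almost surely on $\Omega_+$.

Let ${\cal J}$ be the $\sigma$-field of the shift invariant events of the word
$w^0$, and let $f^j_s$ indicate that the letter $s$ occurs among
$w^j_{1-K},\ldots,w^j_0$.

\begin{prop}\label{limit}
Let $K,X\geq1$ and $R\geq8$.
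\begin{enumerate}
\item If $G(y)$, $y\in M$, are ${\cal J}$-measurable random variables with
$|G|\leq1$ that vanish for $q_2(y)<R$, then
\begin{equation}\label{F}
  \Bigl|\EE\Bigl(f^0_2\,\bigl(G(h(X+1,0))-G(h(X,0)+v_2)\bigr)\Bigr)\Bigr|
  \;\leq\;\frac{CK}{\sqrt{\log R}} \, .
\end{equation}
\item If $G:M\to\CC$ with $|G|\leq1$ vanishes for $q_1(y)<R$, then
\begin{equation}\label{E}
  \Bigl|\EE\Bigl(f^1_1\,G(h(X,0)-h(0,1))-f^0_1\,G(h(X,0)-\xi v_2)\Bigr)\Bigr|
  \;\leq\;\frac{CK}{\sqrt{\log R}} \, .
\end{equation}
\end{enumerate}
\end{prop}
{\sc Proof}: In family $E$, the row is a row of the tiling for $t=0$. For
$t=\infty$, the two lines agree and $h(0,1)=\xi v_2$. So (\ref{E}) is the limit
of Proposition~\ref{mw} as the cylinder grows.

In family $F$, for $t=0$, the upper line is the shift of the lower one, and
$h(0,1)=h(-1,0)$. For $t=\infty$, the lines agree and $h(0,1)=-v_2$. In both
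cases, line $0$ has the same law as in the tiling. After a translation of the
term for $t=0$ by one column, we get (\ref{F}) for functions $G$ of $y$ and of
the $X'$ letters that follow the far point. As only finitely many $y$ occur,
approximation in $L^1$ extends this to functions of all letters that follow it.
Every ${\cal J}$-measurable variable agrees almost surely with such a function,
and with the same one for each position of the far point. \qed

\subsubsection*{Absence of Bragg peaks}

\begin{theorem}\label{thm1}
Let $\mu$ be a limit state of the square-triangle model, for instance one from
the twelvefold sector (\ref{twelve}). For $\mu$-almost every tiling with squares
in all three orientations, the vertex set has a density $d$ and an
autocorrelation $\gamma$, and
\begin{equation}
  (\hat{\gamma})_{pp} \; = \; d^2\,\delta_0 \, .
\end{equation}
In particular, the diffraction measure is continuous on $\RR^2\setminus\{0\}$.
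\end{theorem}
{\sc Proof}: By (\ref{bragg}), we must show, for almost every ergodic component
$m$ of $\mu$ with $m(\Omega_+)=1$, that $\Xi=0$ for all $k\neq0$ simultaneously.
We first confine $k$ to a lattice, and then treat its points one at a time.

Let $\nu_X(y)=\mu(h(X,0)=y\mid{\cal J})$, and apply (\ref{F}) to
\[
  G(y) \; = \; [\rho_2>0]\;[q_2(y)\geq R]\;
  {\rm sgn}\bigl(\nu_{X+1}(y)-\nu_X(y-v_2)\bigr) .
\]
This gives
\begin{multline*}
  \EE\Bigl([\rho_2>0]\sum_y\bigl|\nu_{X+1}(y)-\nu_X(y-v_2)\bigr|\Bigr)
  \;\leq\;\frac{CK}{\sqrt{\log R}} \\
  +\;2\,\mu\bigl(\rho_2>0,\;f^0_2=0\bigr)
  +2\,\mu\bigl(\rho_2>0,\;q_2(h(X,0))<R\bigr) .
\end{multline*}
Letting $X\to\infty$, then $R\to\infty$, and then $K\to\infty$, we see that the
left side tends to zero as $X\to\infty$.

Conditioning on all horizontally invariant events of the tiling gives the same
law of $w^0$ as conditioning on ${\cal J}$, since both laws are determined by the
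frequencies of finite words in $w^0$. By Jensen's inequality, we may therefore
replace $\nu_X$ by the law of $h(X,0)$ in the ergodic component. Fatou's lemma
shows that, for almost every $m$ with $m(\Omega_+)=1$,
\[
  \liminf_{N\to\infty}\frac{1}{N}\sum_{X=1}^N\sum_y
  \bigl|m\bigl(h(X+1,0)=y\bigr)-m\bigl(h(X,0)+v_2=y\bigr)\bigr| \; = \; 0 \, .
\]
For such an $m$ and every $k$, (\ref{phi}) now yields
$\|\Phi\|^2=\theta(v_2)\,\|\Phi\|^2$. So a Bragg peak at $k$ requires
$k\cdot v_2\in\ZZ$. The same argument for the mirror image of $\mu$ gives
$k\cdot v_0\in\ZZ$. These two conditions define a lattice that does not depend on
$m$.

Fix a point $k$ of this lattice, and work in $L^2(\mu)$. Let $I=[\rho_1>0]$,
which is a $\Gamma$-invariant function. Apply (\ref{E}) with
$G(y)=[q_1(y)\geq R]\,\theta(y)$, and remove the cutoffs as before. Both terms
vanish where $I=0$, and we find
\[
  \EE\Bigl(I\,\theta(h(X,0))\,
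  \bigl(\,\overline{\theta(h(0,1))}-\overline{\theta(\xi v_2)}\,\bigr)\Bigr)
  \;\longrightarrow\;0 \qquad (X\to\infty) .
\]
Write $U=U_{(0,1)}$. Averaging over $X$ gives
$\langle I\Phi,UI\rangle=\overline{\theta(\xi v_2)}\,\|I\Phi\|^2$. The vector
$I\Phi$ is the projection of $I$ onto the fixed space of $U_{(1,0)}$, and this
projection commutes with $U$. So the left side equals
$\langle I\Phi,U(I\Phi)\rangle$, and the Cauchy-Schwarz inequality holds with
equality. Consequently,
\[
  U(I\Phi) \; = \; \theta(\xi v_2)\,I\Phi \, .
\]
As $I\Xi$ is the projection of $I\Phi$ onto the vectors fixed by $U$, it vanishes
unless $k\cdot\xi v_2\in\ZZ$. By reflection, $\Xi$ also vanishes on $\Omega_+$
unless $k\cdot\xi^2v_0\in\ZZ$. Only countably many $k$ are concerned, so these
conclusions hold for all of them in almost every ergodic component.

The vectors $v_2,\xi v_2,v_0,\xi^2v_0$ generate $M$. Hence, a Bragg peak at $k$
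requires $k\cdot y\in\ZZ$ for all $y\in M$. Since $M$ is dense, $k=0$. There,
$\Xi=1$, and the intensity is $d^2$. \qed

\subsubsection*{Logarithmic roughness}

The phason coordinate measures the deviation of the lift from its mean plane. Let
$\eta(X)=q_2(h(X,0))$ be the number of letters $2$ among $w^0_1,\ldots,w^0_X$.
Then $Z_X=\eta(X)-\rho_2X$ is one linear component of this deviation at the
vertex $(X,0)$. Note that $\rho_2$ is the density in the individual tiling. A
mixture of different slopes does not contribute to $Z_X$.

\begin{theorem}\label{thm2}
For every limit state $\mu$,
\begin{equation}
  \lim_{\varepsilon\downarrow0}\;\limsup_{X\to\infty}\;
  \mu\Bigl(\Omega_+\cap\bigl\{|Z_X|\leq\varepsilon\sqrt{\log X}\,\bigr\}\Bigr)
  \; = \; 0 \, .
\end{equation}
In particular, if $B\subset\Omega_+$ has positive measure, there is a $c>0$ with
$\EE(Z_X^2\mid B)\geq c\log X$ for all large $X$.
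\end{theorem}
{\sc Proof}: Fix $\varepsilon,\delta>0$ and integers $K,p\geq1$. Write
$\rho=\rho_2$ and $A=\{\delta\leq\rho\leq1-\delta\}$. For large $X$, put
$a=\varepsilon\sqrt{\log X}$, $b=\lceil4a/\delta\rceil$ and
$R=\lfloor\sqrt{X}\rfloor$. Let $P_i$ be the probability of
\[
  A_i \; = \; A\cap\{f^0_2=1\}\cap\bigl\{|\eta(X+i)-i-\rho X|\leq a\bigr\} .
\]
We apply (\ref{F}) with $X+i$ in place of $X$, and with
$G(y)=1_A\cdot[\,|q_2(y)-i-1-\rho X|\leq a\,]$. This function vanishes for
$q_2(y)<R$ when $X$ is large. So $|P_{i+1}-P_i|\leq CK/\sqrt{\log R}$ for all
$i\geq0$.

By stationarity and the ergodic theorem, the inequalities
$|\eta(X+ib)-\eta(X)-\rho ib|<a$ hold for all $0\leq i<p$, outside an event of
probability $o(1)$ as $X\to\infty$. When they hold, $A_{ib}$ implies
$|Z_X-(1-\rho)ib|<2a$. Since $(1-\rho)b\geq4a$ on $A$, this can happen for at
most one $i$. Therefore $\sum_{i=0}^{p-1}P_{ib}\leq1+o(1)$, and
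\[
  \limsup_{X\to\infty}P_0 \;\leq\; \frac{1}{p}+\frac{CpK\varepsilon}{\delta} \, .
\]
Let $\varepsilon\downarrow0$ and then $p\to\infty$. Finally,
$\mu(\Omega_+\setminus(A\cap\{f^0_2=1\}))$ tends to zero as $K\to\infty$ and
$\delta\downarrow0$. \qed

\subsection*{Addendum: The degenerate tilings}

Some restriction like that to $\Omega_+$ is needed in a statement about general
Gibbs measures, as the periodic tiling by triangles shows. We now check that it
does not make our theorems empty.

\begin{prop}
Every invariant measure on $\Omega\setminus\Omega_+$ has zero entropy. If $\mu$
is a limit state along a sequence for which all $n_s/L$ have positive limits,
such as (\ref{twelve}), then $\mu$ has positive entropy. In particular,
$\mu(\Omega_+)>0$.
\end{prop}
{\sc Proof}: The rule for triangles is invariant under rotation by $2\pi/3$. So
we may assume that the missing squares are those with a horizontal edge labelled
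$1$. The six cells in (\ref{cells}) with $s,s'\neq1$ are determined by $(l,s)$.
There are thus at most $3^{2b}$ patterns of $b\times b$ cells, which proves the
first claim.

For the second, start from the tiling by triangles with vertex set $v_0\Gamma$.
Its lines form three parallel classes, with unit normals $(1+\xi)v_2$, $-\xi v_2$
and $v_2$. Pull the tiling apart along each line by a non-negative integer
multiple of its normal. The edges on the line open into strips of unit squares.
The vertices open into hexagons, possibly degenerate, that we fill with
triangles.

The vector $y=(n_0+(1+\xi)n_1)\,v_0$ crosses $n_1$, $n_0$ and $n_0+n_1$ lines of
the three classes. Insert the strips periodically with respect to $y$, with
\[
  k_0=\lfloor n_2/2\rfloor\, , \qquad k_1=k_0+n_1\, , \qquad k_2=n_2-k_0
\]
strips per period in the three classes. The new tiling has the period
\[
  y+k_0(1+\xi)v_2-k_1\xi v_2+k_2v_2 \; = \; n_0v_0+n_1v_1+n_2v_2 \, ,
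\]
so it lives on the cylinder with the letter counts $\bs{n}$.

All these numbers of lines and strips are of order $L$. We can thus give exactly
one strip to a fraction of the lines in each class that is bounded away from
zero. Averaging over translates of the three patterns, we can also arrange that a
fraction of the old vertices, again bounded away from zero, lies on three such
lines. Each of these vertices becomes the centre of a regular dodecagon, whose
filling can be replaced by its rotation through $\pi/6$. Dodecagons at
non-adjacent old vertices do not overlap, and the mean number of new vertices per
old one is bounded. Hence $\log\lambda_E(0)\geq cL$, with $c>0$ independent of
$L$.

So $\mu_{\bs{n}}$ has entropy at least $c$ per cell. By subadditivity (Shearer's
inequality), its restriction to $b\times b$ cells has entropy at least $cb^2$ for
$b\leq L$. This bound passes to the limit $\mu$. Since the entropy is affine, the
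last claim follows from the first two. \qed

\subsection*{Outlook}

For the vertex set of the square-triangle model, the prediction recorded in
\cite{BH} that only the central Bragg peak survives is thus correct in almost
every non-degenerate ergodic component of the transfer matrix ensembles. One
expects the limit state in the sector (\ref{twelve}) to be unique, ergodic and
twelvefold symmetric, so that it is its own only component. We have not proved
this. Nor have we treated Gibbs measures that are not limits of cylinder
ensembles, or scatterers placed on the tiles rather than on the vertices.

The finer structure of the spectrum also remains open. The elastic theory
predicts a matching logarithmic upper bound for the phason variance, and power
law singularities at the former peak positions. Such singularities would be
locally integrable, so they do not by themselves point to a singular continuous
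part. Deciding whether one is present needs better decay estimates than
(\ref{F}) provides.

The intermezzo used little more than a Yang-Baxter equation, a letter at which it
closes up, and the crude bounds (\ref{bounds}). The solvable octagonal tiling of
\cite{dGN8} is therefore a natural next candidate. For rhombus tilings with 8- or
10-fold symmetry, no commuting family is known, and a different idea seems to be
needed.

\end{document}
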